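\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\calH}{\mathcal{H}}
\newcommand{\calK}{\mathcal{K}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calS}{\mathcal{S}}
\newcommand{\frakG}{\mathfrak{G}}
\newcommand{\frake}{\mathfrak{e}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bd}{\mathbf{d}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\II}{I\!I}
\newcommand{\SL}{\operatorname{SL}}
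\newcommand{\Orth}{\operatorname{O}}
\newcommand{\Spin}{\operatorname{Spin}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Ind}{\operatorname{Ind}}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[The optimal exponent in the converse theorem]{The optimal exponent in the converse theorem for Borcherds products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $L$ be an even lattice of signature $(n,2)$ with $n\geq 3$ and Witt rank $2$. The latter condition is automatic for $n\geq 5$. We prove that the $24$-th power of any meromorphic modular form whose divisor is a linear combination of the special divisors of $L$ is the Borcherds lift of a weakly holomorphic form for $L$ with integral principal part. We also show that the exponent $24$ is optimal. In particular, the converse theorem without an exponent is false, and this happens already in prime level.
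\end{abstract}

\maketitle

\section{Introduction}

The multiplicative lift of Borcherds \cite{Bo} produces modular forms on $\Orth(n,2)$ with zeros and poles on special divisors. In this paper we determine how far it is from producing all such forms.

Let $(V,Q)$ be a rational quadratic space of signature $(n,2)$, and let $L\subset V$ be an even lattice with dual $L'$. We write $\D^+$ for the associated hermitian domain and $\Gamma(L)\subset \Orth(L)^+$ for the discriminant kernel. For $m>0$ and $\mu\in L'/L$, the special divisor $Z(m,\mu)$ is the sum of the hyperplanes $\lambda^\perp\subset\D^+$ over all $\lambda\in\mu+L$ with $Q(\lambda)=m$. Modular forms may have rational weight and a multiplier system of finite order, so that some power has integral weight and trivial character. We call a non-zero meromorphic modular form for $\Gamma(L)$ \emph{special} if its divisor is a linear combination of the $Z(m,\mu)$.

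Let $M^!_{k,L^-}$ be the space of weakly holomorphic forms of weight $k=1-n/2$ for the dual Weil representation on $\C[L'/L]$. Its elements have expansions $f=\sum c(m,\mu)e(m\tau)\frake_\mu$, where $e(x)=e^{2\pi ix}$. The following is \cite[Theorem 13.3]{Bo}.

\begin{theorem}[Borcherds]\label{thm:bo}
Let $f\in M^!_{k,L^-}$ have integral principal part, that is, $c(m,\mu)\in\Z$ for $m<0$. Then there is a special modular form $\Psi(z,f)$ of weight $c(0,0)/2$ with divisor
\[
Z(f)=\frac12\sum_{\mu}\sum_{m>0}c(-m,\mu)Z(m,\mu).
\]
Near each zero-dimensional cusp it is given by an infinite product whose exponents are coefficients of $f$.
\end{theorem}

We call the non-zero constant multiples of these forms the \emph{Borcherds products for $L$}. Borcherds asked whether his theorem has a converse \cite[Problem 16.10]{Bo}: is every special form a Borcherds product?

Let $U$ be the hyperbolic plane, and write $M(N)$ for the lattice $M$ with its quadratic form multiplied by $N$. Bruinier gave a positive answer when $L$ splits $U\oplus U$ \cite{Br1}, and later when $L$ splits $U\oplus U(N)$ \cite[Theorem 1.2]{Br2}. In \cite{Br2} he also treated lattices of prime level, allowing passage to a sublattice. Other approaches, through the injectivity of the Kudla--Millson lift, are due to Bruinier and Funke for unimodular lattices \cite{BF2}, to Stein for certain anisotropic discriminant forms \cite{St}, and to Metzler and Zuffetti \cite{MZ}. Recently Metzler proved the converse theorem for $n>3$ when $L$ splits a single copy of $U$ \cite[Theorem 1.1]{Me}.

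If $L$ splits $U$, then $f$ is determined by $Z(f)$, and the integrality of its principal part is automatic. For general $L$ there are non-zero $f$ with $Z(f)=0$. Information on the kernel of the Kudla--Millson lift can then only show that some unspecified power of a special form is a Borcherds product. We prove that one exponent works for all lattices, and we determine it.

\begin{theorem}\label{thm:main}
Let $L$ be an even lattice of signature $(n,2)$ with $n\geq3$ and Witt rank $2$. If $F$ is a special modular form for $\Gamma(L)$, then $F^{24}$ is a Borcherds product for $L$.
\end{theorem}

There is no hypothesis on the level or on splittings over $\Z$, and $L$ is not replaced by a sublattice. The theorem applies to every even lattice with $n\geq 5$. We do not treat Witt rank $1$, which can occur for $n=3,4$.

\begin{theorem}\label{thm:sharp}
\begin{enumerate}
\item[(i)] Let $\Phi_{12}=\Psi(z,1/\Delta)$ be the form of weight $12$ for the even unimodular lattice $\II_{26,2}$, viewed as a special form for $L=\II_{26,2}(11)$. If $\Phi_{12}^h$ is a Borcherds product for $L$, then $12\mid h$.
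\item[(ii)] There are an even lattice $L$ of signature $(28,2)$ and a special form $F$ for $\Gamma(L)$ such that $F^h$ is a Borcherds product for $L$ only if $8\mid h$.
\end{enumerate}
Hence Theorem \ref{thm:main} holds for no smaller exponent than $24$.
\end{theorem}

The lattice in (i) has no proper sublattice of finite index and level $11$. So Theorem 1.4 and the criterion in Theorem 4.2 of \cite{Br2} have to be read up to a power, or with rational principal parts. The reason is that the correction term with trivial divisor used there cannot always be chosen integral. We do not use these two statements. Under a local splitting hypothesis our proof needs no exponent.

\begin{corollary}\label{cor:split}
In Theorem \ref{thm:main}, assume that $L\otimes\Z_q$ splits $U$ for every prime $q$. Then $F$ itself is a Borcherds product for $L$, and all Fourier coefficients of its input are integers.
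\end{corollary}

As in \cite{Br1}, \cite{Br2}, the proof starts from a harmonic Maass form $f$ with $Z(f)=\dv(F)$. We construct an operator $P$ whose kernel is generated by explicit forms with trivial divisor. The Fourier expansion of the theta lift shows that $Pf$ is weakly holomorphic. Here we use an auxiliary large prime, an idea taken from \cite[Proposition 6.4]{Br2}. The congruence subgroup property then shows that \emph{all} coefficients of $Pf$ are integers. This step is modelled on the use of bounded denominators for modular units by Kubert and Lang \cite{KL}.

It remains to remove the denominators of $f$ by subtracting forms with trivial divisor. We show that this can be done, one prime $p$ at a time, after adding a rigid auxiliary level. If $p$ divides the level of $L$, we need the contracting property of the operator $U_p$, familiar from \cite{Se1}, and some classical theta determinants. Removing the auxiliary level costs the factor $24$. The example in Theorem \ref{thm:sharp}(ii) comes from the group $H^4(\SL_2(\F_3),\Z)\cong\Z/24\Z$. It is analogous to Kubert's square roots of Siegel units \cite{Ku}.

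Section \ref{sect:2} contains preliminaries. Section \ref{sect:3} studies forms with trivial divisor, and Section \ref{sect:4} removes denominators. We prove Theorem \ref{thm:main} and Corollary \ref{cor:split} in Section \ref{sect:5}, and Theorem \ref{thm:sharp} in Section \ref{sect:6}.

\section{Preliminaries}\label{sect:2}

Throughout, $L$ is as in Theorem \ref{thm:main}, $k=1-n/2$ and $\kappa=2-k$. The letters $p,q,r$ denote primes, and $L_q\subset V_q$ are the completions.

Let $\calH$ be the space of scalar harmonic Maass forms $g$ of weight $k$, for all congruence subgroups, such that $\xi_k(g)$ is a cusp form; see \cite{BF1}. Let $\calM\subset\calH$ be the subspace of weakly holomorphic forms. We write $H_{k,L^-}\supset M^!_{k,L^-}$ for the vector valued spaces, and $c^+$, $c^-$ for the holomorphic and non-holomorphic Fourier coefficients. The definition of $Z(f)$ extends to $H_{k,L^-}$ by using $c^+$. The multiplicity of $\lambda^\perp$ in $Z(f)$ is
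\begin{equation}\label{eq:mult}
\sum_{t\in\Q_{>0}}c^+(-t^2Q(\lambda),t\lambda),
\end{equation}
where coefficients are extended by zero outside $L'$. Since $k<0$, a harmonic Maass form is determined by its principal parts, and these can be prescribed freely \cite[Chapter 1.3]{Br1}. By \cite{McG}, the space $M^!_{k,L^-}$ has a basis with coefficients in $\Z$.

\subsection{The Weil representation}
Put $G_q=\SL_2(\Q_q)$, $K_q=\SL_2(\Z_q)$, and
\[
K_q'=\left\{\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\in G_q:\ a,d,qb,c/q\in\Z_q\right\},\qquad I_q=K_q\cap K_q'.
\]
We write $\bn(b)=\left(\begin{smallmatrix}1&b\\0&1\end{smallmatrix}\right)$, $\bd(a)=\left(\begin{smallmatrix}a&0\\0&1/a\end{smallmatrix}\right)$, $w=\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)\in K_q$ and $w'=\bd(q)^{-1}w\in K_q'$.

The action $g\mapsto g|_k\gamma^{-1}$ of rational matrices on $\calH$ extends to a smooth action of the metaplectic cover of $\SL_2(\A_f)$. This cover also acts on the Schwartz space $\calS(V(\A_f))$ by the Weil representation. With the appropriate additive character $\psi$, the space $H_{k,L^-}$ consists of the $\SL_2(\hat\Z)$-invariants in $\calH\otimes\C[L'/L]$. From now on we suppress metaplectic covers from the notation.

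Let $R$ be $\C$ or the ring $\calO$ attached to a prime $p$ in Section \ref{sect:2.2}. Let $T$ be a finite set of primes, with $p\in T$ if $R=\calO$. A \emph{module away from $T$} is a smooth $R$-linear representation $X$ of $\prod'_{q\notin T}G_q$, genuine if and only if $n$ is odd. For $q\notin T$, the group $G_q$ acts on $X\otimes\calS(V_q)$, where Schwartz functions take values in $R$. We write $S_q=R[L_q'/L_q]\subset\calS(V_q)$.

For $f\in X\otimes\calS(V_q)$, $m\in\Q_q$ and $x\in V_q$, let $f(m,x)$ be the image of $f(x)$ in the largest quotient $X_m$ of $X$ on which $\bn(b)$ acts by $\psi_q(bm)$. The ring $R$ contains $1/q$ and all roots of unity. Hence these \emph{coefficients} determine $f$, and there is an $R$-linear projection onto the coefficients in any open and closed set of pairs $(m,x)$. We put $\sigma=\sigma_q=q^2\bd(q)$. It identifies $X_{q^2m}$ with $X_m$ in such a way that
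\begin{equation}\label{eq:action}
(\bn(b)f)(m,x)=\psi_q\big(b(m+Q(x))\big)f(m,x),\qquad (\sigma f)(m,x)=f(q^2m,qx).
\end{equation}
For modular forms, the $m$-th Fourier coefficient factors through $X_m$. If $f\in\calH\otimes\calS(V(\A_f))$ is fixed by the diagonal matrices in $K_r$ for all $r\neq q$, then $\sigma$ acts on its Fourier coefficients by
\begin{equation}\label{eq:global}
c^\pm(m,x)\longmapsto c^\pm(q^2m,qx).
\end{equation}
Indeed, $\bd(q)\in G_q$ then acts like $\bd(q)\in\SL_2(\Q)$, which contributes the factor $q^{-k-\kappa}=q^{-2}$.

Let $\eps$ be the projection onto the coefficients with $m+Q(x)\in q\Z_q$. The traces from $I_q$ to $K_q$ and to $K'_q$ are
\begin{equation}\label{eq:traces}
\Tr=\Tr_q=1+\sum_{b\bmod q}\bn(b)w,\qquad \Tr'=w'+q\eps .
\end{equation}
On $\bn(\Z_q)$-invariant elements we have the operator $C=\sum_{b\bmod q^2}\bn(b)\bd(q)$. It equals $\sigma$ followed by the projection onto $m+Q(x)\in\Z_q$. As usual for an operator of type $U_{q^2}$, it lowers the level: if $f$ is fixed by the upper triangular matrices in $K_q$, then $C^jf$ is fixed by $I_q$ for large $j$. On $I_q$-invariants, $C=(\Tr-1)(\Tr'-1)$.

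\subsection{Integral structures}\label{sect:2.2}
Fix a prime $p$ and an isomorphism $\C\cong\bar\Q_p$. Let $\nu$ be the valuation with $\nu(p)=1$, and let $\calO\subset\C$ be its valuation ring. The coefficients of a weakly holomorphic form $f$ for a congruence subgroup are bounded and lie in a finite extension of $\Q_p$ \cite[Theorem 3.52]{Sh1}. We let $\nu(f)$ be their least valuation and call $f$ \emph{integral} if $\nu(f)\geq0$. Congruences also refer to the expansion at $\infty$. A superscript $\circ$ denotes the submodule of integral forms.

For $N\geq3$, elliptic curves with an isomorphism $\mu_N\times\Z/N\Z\cong E[N]$ of determinant $1$ are classified by a smooth affine curve over $\Z$ with geometrically irreducible fibres. By the $q$-expansion principle, its coordinate ring over $\calO$ is the ring of integral weakly holomorphic modular functions of level $N$. See \cite[Chapter II]{Ka}.

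Let $p\in T$. We call a compact open subgroup $K\subset\prod'_{q\notin T}G_q$ \emph{small} if it lies in a product of groups $K_q$ or $K_q'$, and if for some odd $r\notin T$ its $r$-component lies in $K_r$ and has image of order prime to $6$ in $\SL_2(\F_r)$.

\begin{lemma}\label{lem:katz}
\begin{enumerate}
\item[(i)] On $\calM\otimes\calS(V(\A_f))$, the valuation $\nu$ is preserved by $G_q$ for $q\neq p$, by the upper triangular matrices in $K_p$, and by $\sigma_p$.
\item[(ii)] Let $K$ be small and $K_0\subset K$ an open normal subgroup. There is an integral weakly holomorphic modular function $t$, fixed by $K_0$ and $K_p$, with $\sum_{\gamma\in K/K_0}\gamma t=1$. The same holds with $K_p'$ in place of $K_p$.
\item[(iii)] Assertion (ii) holds for the group $K$ of diagonal matrices in $K_p$, with $\bn(\Z_p)$ in place of $K_p$.
\end{enumerate}
\end{lemma}

\begin{proof}
The groups $K_q$ for $q\ne p$ and the upper triangular matrices in $K_p$ act on the above curve over $\calO$. After multiplying by a power of $\eta$, this gives (i) for these groups. The rest of (i) follows from the explicit action of $\bd(q)\in\SL_2(\Q)$.

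In (ii), a substitution $\tau\mapsto a\tau$ moves all groups into $\SL_2(\hat\Z)$. The automorphism group of an elliptic curve has order dividing $24$ and acts faithfully on $E[r]$. Hence the image of $K$ in $\SL_2(\Z/N\Z)$ acts freely on the curve of level $N$, for $N$ prime to $p$ and sufficiently divisible. The trace map of a free action on an affine scheme is onto the invariant functions, which gives $t$. The group in (iii) also acts freely once $N$ has an odd prime factor $r\neq p$. In that case we finally project $t$ onto the $\bn(\Z_p)$-invariants.
\end{proof}

We call a module $X$ \emph{acyclic} if $H^i(K,X\otimes W)=0$ for all $i>0$, all small $K$, and all smooth representations $W$ of $K$ on finite free $R$-modules (genuine if $X$ is). Complex vector spaces are acyclic, and for $R=\C$ we regard every compact open subgroup as small. A module $X$ is also acyclic if it is equivariantly a module over the integral weakly holomorphic modular functions fixed by $K_p$, or by $K'_p$. Indeed, multiplication by $t$ is an endomorphism of $(X\otimes W)^{K_0}$ whose trace under $K/K_0$ is the identity.

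\section{Vector valued modular forms with trivial divisor}\label{sect:3}

Let $X$ be a module away from $T$, let $q\notin T$, and put $X_q^\infty=(X\otimes S_q)^{\bn(\Z_q)}$. The coefficients of its elements are indexed by the pairs $(m,\mu)$ with $\mu\in L_q'/L_q$ and $m+Q(\mu)\in\Z_q$. We call such a pair \emph{primitive} if $\mu$ contains a primitive vector $x$ of $L_q'$ with $m+Q(x)\in q\Z_q$. By Hensel's lemma, we can then change $x$ by an element of $qL_q$ so that $Q(x)=-m$. Let $\Pi$ be the projection onto the primitive pairs. From \eqref{eq:action} we see that for $u\in X_q^\infty$,
\begin{equation}\label{eq:Pi}
Cu\in X_q^\infty\iff \Pi u=0 .
\end{equation}

Choose $j\geq1$ with $q^{j-1}L_q'\subset L_q$ and a primitive isotropic vector $y_0\in L_q'$, and put $y=q^{-j}y_0$. We define endomorphisms of $X_q^\infty$ by
\[
(\tilde Hf)(m,\mu)=\sum_{i\geq0}\big((\sigma^if)(m,\mu)-(\sigma^if)(m,y)\big),
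\]
\[
H=(1-\Pi)\tilde H,\qquad P=P_q=1-(1-C)H.
\]
The terms with $i\geq 2j$ vanish. These operators commute with the groups and operators attached to other primes. For $X=\calM$ they preserve integrality, also when $q=p$. If $L_q$ splits $U$, then every pair is primitive and $P_q=1$.

\begin{lemma}\label{lem:H}
\begin{enumerate}
\item[(i)] If $\Pi u=0$, then $H(1-C)u=u$ and $P(1-C)u=0$.
\item[(ii)] Each coefficient $(Pf)(m,\mu)$ is a $\Z$-linear combination, independent of $f$, of finite sums
\[
[x,x']=\sum_{i\in\Z}\big((\sigma^if)(m,x)-(\sigma^if)(m,x')\big),
\]
where $x,x'\in V_q$ are non-zero vectors of norm $-m$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $f=(1-C)u$, the sum defining $(\tilde Hf)(m,\mu)$ telescopes to $u(m,\mu)-(\sigma^ju)(m,y)$. The last term vanishes because $(q^{2j}m,y_0)$ is primitive. This gives (i).

On the pairs $(m,\mu)$ we have
\[
Pf=\big(f-(1-\sigma)\tilde Hf\big)+\Pi\tilde Hf-\sigma\Pi\tilde Hf .
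\]
The first term telescopes to $[y,y/q]$. The second is $0$ or $[x,y]$, with $x\in\mu$ primitive of norm $-m$. The third is $0$ or $[x/q,y/q]$, with $x\in q\mu+L_q$ primitive of norm $-q^2m$. Finally $q^{2j}m\in q\Z_q$. So Hensel's lemma allows us to replace $y$ and $y/q$ by vectors of norm $-m$ without changing any term.
\end{proof}

We now put
\[
\calK_q(X)=\{u\in(X\otimes S_q)^{I_q}:\ \Tr'u=0\}.
\]

\begin{lemma}\label{lem:exact}
Every $u\in\calK_q(X)$ satisfies $\Tr u=(1-C)u$ and $\Pi u=0$. The sequence
\[
0\longrightarrow\calK_q(X)\xrightarrow{\ \Tr\ }(X\otimes S_q)^{K_q}\xrightarrow{\ P\ }X_q^\infty
\]
is exact.
\end{lemma}

\begin{proof}
For any $I_q$-invariant $u$ we have
\begin{equation}\label{eq:1-C}
(1-C)u=\Tr(u-\Tr'u)+\Tr'u .
\end{equation}
Together with \eqref{eq:Pi} and Lemma \ref{lem:H}(i), this proves everything except that the kernel of $P$ lies in the image of $\Tr$.

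Let $f$ be $K_q$-invariant with $Pf=0$. Then $f=(1-C)u$ with $u=Hf$. A diagonal $\gamma\in K_q$ commutes with $C$, so $\Pi\gamma u=0$ by \eqref{eq:Pi}, and $\gamma u=H(1-C)\gamma u=Hf=u$. Taking $l$ large in the identity $u=C^lu+\sum_{i<l}C^if$, we see that $u$ is $I_q$-invariant. By \eqref{eq:1-C}, the element $\Tr'u$ is fixed by $K_q$ as well as $K_q'$, hence by $G_q$. Its support in $V_q$ is compact, open and stable under $q^{\pm1}$, and therefore empty.
\end{proof}

\begin{lemma}\label{lem:W}
There is a finite free $R$-module $W_q$ with a smooth action of $K'_q$ such that $\calK_q(X)=(X\otimes W_q)^{K_q'}$, functorially in $X$.
\end{lemma}

\begin{proof}
Let $W_q$ be the kernel of the natural map $\Ind_{I_q}^{K_q'}S_q\to\calS(V_q)$. By Frobenius reciprocity it suffices to show that the image is a direct summand as an $R$-module. The source is $w'S_q\oplus\bigoplus_{b\bmod q}\bn(b/q)S_q$. The first summand has a basis which maps to the characteristic functions of the disjoint sets $q(\mu+L_q)$. After a Fourier transform in $b$, the second has a basis which maps to those of the disjoint sets $\{x\in\mu+L_q:\ Q(x)\equiv a\bmod q\}$. The resulting matrix is a submatrix of the incidence matrix of a bipartite graph. Hence it is totally unimodular.
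\end{proof}

Let $\Sigma$ be a finite set of primes disjoint from $T$, and put $P_\Sigma=\prod_{q\in\Sigma}P_q$. For $J\subset\Sigma$, let $\calK_J(X)$ be obtained from $X$ by applying $\calK_q$ for $q\in J$ and $(\,\cdot\otimes S_q)^{K_q}$ for $q\in\Sigma\setminus J$. The commuting maps $\Tr_q$ make these modules into a Koszul complex $\calK_\bullet(X)$.

\begin{proposition}\label{prop:koszul}
The functors $\calK_J$ preserve acyclic modules and short exact sequences of acyclic modules. If $X$ is acyclic, then
\[
\cdots\longrightarrow\bigoplus_{q\in\Sigma}\calK_{\{q\}}(X)\longrightarrow\calK_\emptyset(X)\longrightarrow P_\Sigma\calK_\emptyset(X)\longrightarrow0
\]
is an exact sequence of acyclic modules. All these sequences stay exact when we take invariants under a small group.
\end{proposition}

\begin{proof}
If $K$ is small away from $T\cup\{q\}$, then $K_q\times K$ and $K_q'\times K$ are small. Letting $K$ shrink, we see that $X\otimes S_q$ and $X\otimes W_q$ have no higher cohomology under $K_q$ and $K_q'$, respectively. The first assertion now follows from Lemma \ref{lem:W} and the Hochschild--Serre spectral sequence.

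For the second we use induction on $\Sigma$. Suppose that $\calK_\bullet(X)$ resolves $Y=P_\Sigma\calK_\emptyset(X)$. Then $Y$ is acyclic. The complex for $\Sigma\cup\{q\}$ is the cone of $\calK_q(\calK_\bullet(X))\to(\calK_\bullet(X)\otimes S_q)^{K_q}$. By the first assertion it is quasi-isomorphic to $\calK_q(Y)\to(Y\otimes S_q)^{K_q}$, and Lemma \ref{lem:exact} applies. The last assertion holds for any bounded exact sequence of acyclic modules.
\end{proof}

From now on $\Sigma$ contains the prime divisors of $2|L'/L|$. Let $u\in\calK_{\{q\}}(\calH)$ be fixed by $K_r$ for all $r\notin\Sigma$. Then $\Tr_qu=(1-C)u$ lies in $H_{k,L^-}$, and the sum \eqref{eq:mult} telescopes by \eqref{eq:global}. Thus
\begin{equation}\label{eq:Z0}
Z(\Tr_qu)=0 .
\end{equation}

\section{Removing denominators}\label{sect:4}

We fix $p$ and $\calO$ as in Section \ref{sect:2.2}. Proposition \ref{prop:koszul} applies over $\calO$ to the primes $q\neq p$. Here we treat the prime $p$ itself.

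\subsection{Retractions}
Let $\calM_*$ be the graded ring of weakly holomorphic forms of all levels and all weights in $\frac12\Z$. A \emph{unit} is a unit of $\calM_*^\circ$. Let $M$ be an even $\Z_p$-lattice and $E\subset\calS(M\otimes\Q_p)$ a subspace. A \emph{retraction} onto $E$ is an $\calM_*$-linear map $\calM_*\otimes\calS(M\otimes\Q_p)\to\calM_*\otimes E$ which preserves weights and integrality and is the identity on $E$.

We write
\[
\vartheta(z)=\sum_{l\in\Z}(-1)^le\big((l+\tfrac12)^2\tau'/2+(l+\tfrac12)z\big),
\]
and $\vartheta_2,\vartheta_3,\vartheta_4$ for the even Jacobi theta functions. Here $\tau'$ is a rational multiple of $\tau$. By the triple product identity, all four are units if $z\in\Q$ has odd prime denominator different from $p$.

\begin{lemma}\label{lem:retr}
There is a $K_p$-equivariant retraction onto $\C[M'/M]$. If $Q(M)\subset p\Z_p$, there is a $K_p'$-equivariant retraction onto $\C[pM'/M]$.
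\end{lemma}

\begin{proof}
The second assertion follows from the first for $M(1/p)$ by substituting $p\tau$ for $\tau$.

Suppose first that $M=\Z_p$ with $Q(x)=ax^2$, where we may take $a\in\Z_{>0}$. Let $d$ be the $p$-part of $2a$. Let $r$ be a large prime, and let $\chi$ be the character of $\Z[1/p]/r\Z[1/p]$ with $\chi(1/d)=e(1/r)$. The theta series
\[
\theta_i(\varphi)=\sum_{x\in\Z[1/p]}\varphi(x)\chi(x)^ie(ax^2\tau)
\]
define $G_p$-equivariant maps $\calM_*\otimes\calS(\Q_p)\to\calM_*$ which preserve integrality. Put $\tau'=2a\tau/d$ and $z_i=i/r$. On the standard basis of $\C[M'/M]$, the maps $\theta_1,\dots,\theta_d$ have the matrix
\[
\Theta=\Big(\sum_{l\equiv j\ (d)}e(l^2\tau'/2d+lz_i)\Big)_{i,j}.
\]
The Macdonald identity of type $A_{d-1}$ \cite{Ma} gives
\[
\det\Theta=\pm\,\eta(\tau')^{-(d-1)(d-2)/2}\,\vartheta^*(z_1+\dots+z_d)\prod_{i<j}\vartheta(z_i-z_j),
\]
where $\vartheta^*=\vartheta$ for even $d$ and $\vartheta^*=\vartheta_3$ for odd $d$. This is a unit. Hence there is a unique retraction $\rho$ with $\theta_i\circ\rho=\theta_i$ for $1\le i\le d$, and it is equivariant by uniqueness.

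Tensor products of retractions give the lemma for diagonal lattices, and so for odd $p$. Let $p=2$. An even unimodular binary lattice $M$ has a diagonal sublattice of index $2$. Let $\Theta,\Theta'$ be the $2\times2$ matrices of its two summands. The values of the maps $\theta_i\otimes\theta_j'$ on $\one_M$ form the matrix $\Theta\,{}^t\Theta'$, whose determinant is a unit. So some combination $\theta$ of these maps, with integral $K_2$-invariant coefficients, has $\theta(\one_M)=1$. We take $\rho(\varphi)=\theta(\varphi)\one_M$.

Every even $\Z_2$-lattice becomes a sum of such lattices and lattices of rank one after adding suitable lattices $M_1$ of rank one. It remains to cancel $M_1$. The first column $g$ of $\Theta^{-1}$ for $M_1$ is integral and $K_2$-invariant, and $\theta_1(g)=1$. If $\rho$ is a retraction for $M\oplus M_1$, then $\varphi\mapsto\theta_1(\rho(\varphi\otimes g))$ is one for $M$.
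\end{proof}

\subsection{The prime $p$}

\begin{proposition}\label{prop:p}
Let $f\in(\calM\otimes S_p)^{K_p}$, and assume that $P_pf$ is integral. Then $f-\Tr_p\tilde u$ is integral for some $\tilde u\in\calK_p(\calM)$.
\end{proposition}

\begin{proof}
Suppose that $\nu(f)<0$. Choose $a,\varpi\in\calO$ with $\nu(a)=-\nu(f)$ and $\nu(\varpi)=\min(1,\nu(a))$. All congruences below are modulo $\varpi$. Put $b=af$ and $u=Hb$. Then $u$ is integral, $\Pi u=0$ and $(1-C)u\equiv b$. It suffices to find $\tilde u\in\calK_p(\calM)$ with $\tilde u\equiv u$. For then $f-\Tr(\tilde u/a)$ has the same image under $P$ as $f$ and valuation at least $\nu(f)+\nu(\varpi)$, and we can iterate.

1. We first find an $I_p$-invariant $u_1\in\calM\otimes\calS(V_p)$ with $u_1\equiv u$ and $\Tr'u_1=0$. For $I_p$-invariant $g$ put $\nu'(g)=\nu(p\,wg)=\nu(w'g)-1$. From \eqref{eq:traces} we get
\begin{equation}\label{eq:nutr}
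\nu(\Tr'g)\geq1+\min(\nu(g),\nu'(g)).
\end{equation}
The same formulas show that $\Tr-1$ and $\Tr'-1$ turn lower bounds $(\alpha,\beta)$ for $(\nu,\nu')$ into the lower bounds $(\beta,\min(\beta,\alpha+1))$ and $(\min(\alpha,\beta+1),\alpha)$, respectively. So $C$ turns them into $(\alpha,\min(\alpha,\beta+2))$.

As in the proof of Lemma \ref{lem:exact}, we have $\gamma u=H(1-C)\gamma u\equiv u$ for diagonal $\gamma\in K_p$. Take $t$ from Lemma \ref{lem:katz}(iii), for a subgroup $K_0$ fixing $u$. Then $g=\sum_\gamma\gamma(tu)$ is congruent to $u$ and is fixed by the upper triangular matrices in $K_p$. For large $l$, the form $g_1=C^lg+\sum_{i<l}C^ib$ is therefore $I_p$-invariant with $\nu(g_1),\nu'(g_1)\geq0$. Moreover $g_1\equiv u$. By \eqref{eq:nutr} we may take $u_1=g_1-\Tr'g_1/(p+1)$.

2. We now correct the values of $u_1$. If $L_p$ splits $U$, then $u=0$ and there is nothing to do. Otherwise, the Jordan decomposition and Hensel's lemma give $L_p=M_0\oplus M_1$ with $Q(M_1)\subset p\Z_p$, where either
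\begin{enumerate}
\item[(a)] $M_0$ is unimodular of rank $s\leq2$ and anisotropic modulo $p$, or
\item[(b)] $p=2$ and $M_0=\Z_2^s$ with $s\ge1$ and $Q(x)=\sum a_ix_i^2$ for odd integers $a_i>0$.
\end{enumerate}
A pair $(m,\mu)$ is primitive if the $M_1$-component of $\mu$ is not in $pM_1'/M_1$. So $u$ takes values in $\C[M_0'/M_0]\otimes E$, where $E=\C[pM_1'/M_1]$. We apply the $K_p'$-equivariant retraction onto $E$ to $u_1$. This preserves the properties in Step 1. Hence we may assume that $u_1$ takes values in $\calS(M_0\otimes\Q_p)\otimes E$.

3. In case (a), let $\rho$ be a $K_p$-equivariant retraction onto $\C\one_{M_0}$, and put $u_2=\rho u_1$. Then $u_2\equiv\rho u=u\equiv u_1$. The relation $\Tr'u_1=0$ gives $p\,wu_1=-\sigma\eps u_1\equiv-\sigma\eps u$. Since $\Pi u=0$, the form $\sigma\eps u$ takes values in $S_p$, so $\rho$ fixes it. Hence also $p\,wu_2\equiv p\,wu_1$. By \eqref{eq:nutr}, the form $v=\Tr'u_2=\Tr'(u_2-u_1)$ is divisible by $p\varpi$.

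The form $v$ takes values in $W\otimes E$, where $W$ is the span of $K_p'\one_{M_0}$. The space $W$ consists of the functions on $M_0/pM_0$ which depend only on $Q$ modulo $p$. Its dimension is $1$, $(p+1)/2$ or $p$ for $s=0,1,2$; note that $p$ is odd if $s=1$. It is irreducible, because its $\bn(1/p)$-invariants are spanned by the generator $\one_{pM_0}$. Let $\pi$ be the orthogonal projection of $W$ onto $\C\one_{M_0}$, that is, the average over $M_0/pM_0$. By Schur's lemma,
\[
\sum_{\gamma\in K_p'/I_p}\gamma\pi\gamma^{-1}=c,\qquad c=(p+1)/\dim W .
\]
Thus $\Tr'(\pi v)=cv$. In each case $p\,c^{-1}\pi$ preserves integrality. So we can take $\tilde u=u_2-c^{-1}\pi v$.

4. In case (b), let $\phi_2,\phi_3,\phi_4$ be the $s$-th tensor powers of $\one_{1/2+\Z_2}$, $\one_{\Z_2}$ and $(-1)^x\one_{\Z_2}$. Let $W$ be their span. The group $K_2'$ permutes the lines $\C\phi_\alpha$: the element $\bn(1/2)$ interchanges $3$ and $4$, the element $w'$ interchanges $2$ and $4$, and $I_2$ is the stabilizer of $4$. We write $g^{(\alpha)}$ for the three components of a form $g$ with values in $W\otimes E$.

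On a class in $M_0'/M_0$ other than $0$ and $(\frac12,\dots,\frac12)$, the form $Q$ is not constant modulo $2$. So $\Pi u=0$ implies
\[
u=u^{(2)}+u^{(3)},\qquad \bn(1/2)u^{(2)}=-u^{(2)}.
\]

There is a $K_2'$-equivariant retraction $\rho$ onto $W$. To see this, consider the maps $\theta_i\otimes\theta_1\otimes\dots\otimes\theta_1$ for $i=1,2,3$, in the notation of the proof of Lemma \ref{lem:retr}. They send $\phi_\alpha$ to $\vartheta_\alpha(2z_i)$, with $\tau'=2a_1\tau$, times a unit independent of $i$. On the integral basis $\phi_2$, $(\phi_3\pm\phi_4)/2$, their determinant is therefore a unit times
\[
\tfrac12\det\big(\vartheta_\alpha(2z_i)\big)=\pm\,\eta(\tau')^{-3}\prod_{i<j}\vartheta(z_i+z_j)\vartheta(z_i-z_j).
\]
This classical identity is the Vandermonde determinant of the $\wp(z_i)$. The right hand side is a unit, so we obtain $\rho$ as before.

Let $\wp_2,\wp_3,\wp_4$ be the values of $(2\pi i)^{-2}\wp$, for the lattice $\Z+2\tau\Z$, at $\frac13+\frac12$, $\frac13+\frac12+\tau$ and $\frac13+\tau$. The group $K_2'$ permutes them in the same way as the lines $\C\phi_\alpha$. The formula
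\[
(2\pi i)^{-2}(\wp(x)-\wp(y))=-\eta^6\,\frac{\vartheta(x+y)\vartheta(x-y)}{\vartheta(x)^2\vartheta(y)^2}
\]
shows that $A=\wp_4-\wp_2$ and $B=(\wp_4-\wp_3)/2$ are units. Since $\Tr'u_1=0$, we have $\frac12\Tr'(\wp_4u_1)=\eps(Au_1)$. Hence $v=\rho\,\eps(Au_1)$ is $K_2'$-invariant, and
\[
v\equiv\eps(Au)=\eps(Au^{(3)})+Bu^{(2)} .
\]
As $Q$ takes both parities on $M_0$, this gives $2v^{(3)}\equiv Au^{(3)}$ and $v^{(2)}\equiv Bu^{(2)}$. So the form
\[
\tilde u=\frac{2v^{(3)}}{\wp_4-\wp_2}+\frac{2v^{(2)}}{\wp_4-\wp_3}
\]
is congruent to $u$. It is $I_2$-invariant with values in $S_2$. Its trace $\Tr'\tilde u$ is the sum of $2v^{(\alpha)}/(\wp_\beta-\wp_\gamma)$ over all permutations $(\alpha,\beta,\gamma)$ of $(2,3,4)$, which is zero.
\end{proof}

\begin{theorem}\label{thm:lift}
Let $p\in\Sigma$, and let $r\notin\Sigma$ be a prime with $r\equiv11\pmod{12}$. If $f\in M^!_{k,L^-}$ and $P_\Sigma f$ is integral, then there is an integral $f'\in M^!_{k,L^-}$ with $Z(f')=2(r+1)Z(f)$.
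\end{theorem}

\begin{proof}
Put $X=(\calM\otimes S_p)^{K_p}$, and let $Y\subset X$ be the $\calO$-submodule of forms whose image under $P_p$ is integral. These are modules away from $\{p\}$. By Proposition \ref{prop:p} and Lemmas \ref{lem:H}(i) and \ref{lem:exact}, there is an exact sequence
\begin{equation}\label{eq:Y}
0\longrightarrow\calK_p(\calM)^\circ\longrightarrow X^\circ\oplus\calK_p(\calM)\longrightarrow Y\longrightarrow0 .
\end{equation}
The first two terms are acyclic by the criteria at the end of Section \ref{sect:2.2}. Hence so are $Y$ and $X/Y$.

Let $K\subset\prod_{q\notin\Sigma}K_q$ be the subgroup of matrices which modulo $r$ are upper triangular with squares on the diagonal. It has index $2(r+1)$. Its image modulo $r$ has order $r(r-1)/2$, so it is small. We apply Proposition \ref{prop:koszul} to the set $\Sigma\setminus\{p\}$ and take $K$-invariants. By hypothesis, $P_{\Sigma\setminus\{p\}}$ kills the image of $f$ in $\calK_\emptyset(X/Y)^K$. So this image is a sum of traces of elements of $\calK_{\{q\}}(X/Y)^K$. We lift these elements to $u_q\in\calK_{\{q\}}(X)^K$. Then $f-\sum_{q\neq p}\Tr_qu_q$ lies in $\calK_\emptyset(Y)^K$. Using \eqref{eq:Y} we obtain
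\[
f=\tilde f+\sum_{q\in\Sigma}\Tr_qu_q ,
\]
where all terms are $K$-invariant and $\tilde f$ is integral. We take the trace from $K$ to $\prod_{q\notin\Sigma}K_q$ and use \eqref{eq:Z0}.
\end{proof}

\section{Special divisors and the converse theorem}\label{sect:5}

Let $c(m,\mu)$ be a function on $\Q\times L'/L$, extended by zero to $\Q\times V(\A_f)$. Let $m\in\Z[1/\Sigma]$, and for each $q\in\Sigma$ let $x_q,x_q'\in V_q$ be non-zero of norm $-m$. We call
\[
\delta(c)=\sum_t\sum_{J\subset\Sigma}(-1)^{|J|}c(t^2m,tx_J)
\]
a \emph{difference} of $c$. Here $t$ runs through the subgroup of $\Q_{>0}$ generated by $\Sigma$. The vector $x_J$ has the components $x'_q$ for $q\in J$, $x_q$ for $q\in\Sigma\setminus J$, and $0$ elsewhere. The inner sum vanishes for all but finitely many $t$. Lemma \ref{lem:H}(ii) and \eqref{eq:global} give the following for $f\in H_{k,L^-}$:
\begin{equation}\label{eq:diff}
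\text{the Fourier coefficients of $P_\Sigma f$ are $\Z$-linear combinations of differences of $c^\pm$.}
\end{equation}

\subsection{Products in one variable}
Let $\ell\in L$ be primitive isotropic with $L'\cap\Q\ell=\Z\ell/N$. All prime factors of $N$ lie in $\Sigma$. Let $\lambda\perp\ell$ be such that $\lambda,\ell/N$ is a basis of $L'\cap(\Q\lambda+\Q\ell)$. For $t\in\Z_{>0}$, $s\in\frac1N\Z/\Z$ and $a\in(\Z/N\Z)^\times$ we put
\[
c_t(s)=c(-t^2Q(\lambda),t\lambda+s\ell),\qquad
E_{\lambda,a}(X)=\prod_{t,s}\big(1-e(as)X^t\big)^{c_t(s)}\in\C[[X]].
\]

\begin{lemma}\label{lem:one}
\begin{enumerate}
\item[(i)] If $E_{\lambda,a}=1$ for all $\ell,\lambda,a$, then all differences of $c$ vanish.
\item[(ii)] If $c$ is rational and the coefficients of $E_{\lambda,1}$ are algebraic integers for all $\ell,\lambda$, then all differences of $c$ are integers.
\end{enumerate}
\end{lemma}

\begin{proof}
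1. The space $V_q$ contains two orthogonal hyperbolic planes. So the group generated by the Eichler transformations is transitive on the non-zero vectors of a given norm. It is already generated by the maps $x\mapsto x-(x,u)v+(x,v)u$ with $u,v$ spanning a totally isotropic plane. Such a map moves $x$ by an isotropic vector orthogonal to $x$, which is zero or independent of $x$. Since $\delta$ is additive along chains of vectors, we may assume that each $x_q'-x_q$ is a non-zero vector of this kind.

Moreover, $\delta$ is locally constant in the vectors. By strong approximation for $\Spin(V)$, we may assume that all $x_q$ equal one vector $x\in V$ which is integral outside $\Sigma$. The projective quadric of $x^\perp$ has a smooth rational point. By weak approximation on it, we may assume that $x_q'=x+s_q\ell$ with $s_q\in\Q_q$ and one primitive isotropic $\ell\in L\cap x^\perp$.

2. Write $x=t_0\lambda+s_0\ell$ with $t_0>0$ and $\lambda$ as above. We identify $\A_f/\hat\Z$ with $\Q/\Z$. Then $\delta(c)=\sum_tc_{tt_0}(\alpha_t)$, where
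\[
\alpha_t=\sum_{J\subset\Sigma}(-1)^{|J|}\Big[t\Big(s_0+\sum_{q\in J}s_q\Big)\Big]\in\Z[\Q/\Z],
\]
and the functions $c_t$ are extended by zero and by linearity. We have $\alpha_t=0$ if $ts_q\in\Z_q$ for some $q$, so only finitely many $c_t$ occur. For $q\in\Sigma$, the element $\alpha_{qt}$ is the image of $\alpha_t$ under multiplication by $q$ on $\Q/\Z$.

Let $q\mid N$. Subtract a constant from $c_t$ on a coset $s+\frac1q\Z$, and add it to $c_{qt}(qs)$. By the last remark, this move does not change $\delta(c)$. It does not change the $E_{\lambda,a}$ either, because $\prod_{\zeta^q=1}(1-\zeta X)=1-X^q$.

3. Let $t$ be minimal with $c_t\neq0$. The coefficient of $X^t$ in $E_{\lambda,a}$ is $-\sum_sc_t(s)e(as)$. In case (i) it vanishes for all units $a$. In case (ii) it lies in $\Z[e(1/N)]$ for $a=1$. So it vanishes after we subtract a $\Z$-valued function from $c_t$, and then it vanishes for all units $a$ by Galois conjugation. This subtraction changes $\delta(c)$ by an integer and preserves the hypothesis on $E_{\lambda,1}$.

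In both cases $c_t$ is now a sum of functions, each invariant under a subgroup of prime order. Hence the moves of Step 2 make it zero. After finitely many repetitions, all $c_t$ occurring in $\delta(c)$ vanish.
\end{proof}

\subsection{The differences attached to a special form}
Choose $\ell'\in L'$ with $(\ell,\ell')=1$ and put $V_0=\ell^\perp\cap\ell'^\perp$. We realize $\D^+$ as a tube domain in $V_0\otimes\C$.

\begin{proposition}\label{prop:diff}
Let $F$ be special, and let $f\in H_{k,L^-}$ have rational principal part with $Z(f)=\dv(F)$.
\begin{enumerate}
\item[(i)] All differences of $c^-$ vanish.
\item[(ii)] If $f$ is weakly holomorphic, then all differences of $c^+$ are integers.
\end{enumerate}
\end{proposition}

\begin{proof}
(i) Put $c=\overline{c^-}$. For $m>0$, the number $c(-m,\mu)$ is a fixed multiple of $m^{-n/2}b(m,\mu)$, where $b$ denotes the coefficients of the cusp form $\xi_k(f)$ of weight $\kappa$. For $m\le0$ it vanishes, so we need only consider $Q(\lambda)>0$. We have $\log E_{\lambda,a}=-\sum_j\omega_j(a)X^j$ with
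\[
\omega_j(a)=\sum_{d\mid j}\frac1d\sum_sc_{j/d}(s)e(ads).
\]
By \cite[Theorem 4.23]{Br1}, the regularized theta lift $\Phi(z,f)$ equals $-4\log\|F\|_{Pet}$ up to an additive constant. So the smooth form $dd^c\Phi(z,f)$ is a multiple of the K\"ahler form, and its non-constant Fourier coefficients vanish. By \cite[Theorem 5.9]{Br1} or \cite[Theorem 4.1]{Br2}, the coefficient of index $j\lambda$ is a non-zero multiple of
\[
\sum_{d\mid j}d^{n-1}\sum_se(ds)\,b\big(Q(j\lambda/d),j\lambda/d+s\ell\big).
\]
Hence $\omega_j(1)=0$ for all $j$.

Now fix $j$ and $a$, and let $r\to\infty$ through the primes congruent to $a$ modulo $N$. For fixed $m$ we have $b(r^2m,\mu)=O(r^{\kappa-1})$. This is Deligne's bound \cite{De2}, combined with the Shimura correspondence \cite{Sh2} if $n$ is odd. Thus $c_{rt}(s)=O(r^{-n/2})$. Sorting the divisors $d$ of $rj$ according to whether $r\mid d$, we find
\[
0=\omega_{rj}(1)=r^{-1}\omega_j(a)+O(r^{-n/2}).
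\]
Since $n\geq3$, it follows that $\omega_j(a)=0$. Lemma \ref{lem:one}(i) applies.

(ii) The coefficients $c=c^+$ are rational with bounded denominators. For a suitable $h>0$, the function $hc$ is $\Z$-valued, and $F^h/\Psi(z,hf)$ is constant by the Koecher principle. Fix $\ell$ and $\lambda$, and choose $y\in V_0$ in a Weyl chamber of $f$ with $(\lambda,y)\neq0$. Replacing $\lambda$ by $-\lambda$ conjugates $E_{\lambda,1}$, so we may assume $(\lambda,y)>0$. If $\Im(z)$ is a large multiple of $y$, the product in Theorem \ref{thm:bo} gives
\begin{equation}\label{eq:prod}
F(z)=\mathrm{const}\cdot e((\varrho,z))\prod_{\lambda'}E_{\lambda',1}\big(e((\lambda',z+\ell'))\big).
\end{equation}
Here $\varrho$ is the Weyl vector. The product runs over the rational planes in $\ell^\perp$ which contain $\ell$ and are not orthogonal to $y$, with basis vectors $\lambda'$ as above satisfying $(\lambda',y)>0$.

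Let $a\in V_0$. The function $F(z+a)/F(z)$ transforms with a character of finite order under an arithmetic subgroup of $\Spin(V)(\Q)$. Since $\dim V\geq5$ and $V$ has Witt rank $2$, every arithmetic subgroup of $\Spin(V)(\Q)$ is a congruence subgroup \cite{Kn}. Hence $F(\tau y+a)/F(\tau y)$ is a modular function of $\tau$ for a congruence subgroup of $\SL_2(\Z)$. Let $Y_a$ be its expansion, normalized to have constant term $1$.

Fix $p$ and $\calO$. The series $Y_a$ is a quotient of two modular forms. So it lies in the fraction field of $\calO_1[[e(\tau/M)]]$ for some $M$, where $\calO_1$ is the ring of integers of a finite extension of $\Q_p$. This power series ring is normal, and it contains $Y_a^h$ by \eqref{eq:prod}. Hence $Y_a$ is integral.

Give the monomial $X^j$ in $E_{\lambda',1}$ the degree $j(\lambda',y)$. Only finitely many non-zero terms have degree below a given bound. Suppose that some $E_{\lambda',1}$ is not integral, and let $d$ be the least degree of a non-integral term. Write the non-integral terms of degree $d$ in the factors of \eqref{eq:prod} as $\beta_ie((\lambda_i,z))$. The $\lambda_i$ are distinct and non-zero modulo $\Q\ell$. Modulo $\calO$, the coefficient of $e(d\tau)$ in $Y_a$ is
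\[
\sum_i\beta_i\big(e((\lambda_i,a))-1\big).
\]
We average this against $e(-(\lambda_1,a))$ over $a\in r^{-1}(L\cap V_0)/(L\cap V_0)$, for a large prime $r$. This gives $\beta_1\in\calO$, a contradiction. As $p$ and $\calO$ were arbitrary, Lemma \ref{lem:one}(ii) applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main} and Corollary \ref{cor:split}]
Choose $f\in H_{k,L^-}$ with rational principal part and $Z(f)=\dv(F)$. By Proposition \ref{prop:diff}(i) and \eqref{eq:diff}, the operator $P_\Sigma$ kills the image of $f$ in $\calK_\emptyset(\calH/\calM)$. Proposition \ref{prop:koszul} with $R=\C$ shows that $f$ becomes weakly holomorphic after subtracting forms as in \eqref{eq:Z0}. Since $M^!_{k,L^-}$ has a rational basis, we may therefore assume that $f$ is weakly holomorphic and rational.

By Proposition \ref{prop:diff}(ii) and \eqref{eq:diff}, the form $P_\Sigma f$ now has coefficients in $\Z$, for every $\Sigma$. Under the hypothesis of Corollary \ref{cor:split} we have $P_\Sigma=1$, so the corollary follows.

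Let $B\subset M^!_{k,L^-}$ be the group of forms whose principal part has coefficients in $\Z$. Then $B\otimes\calO$ is the module of forms whose principal part has coefficients in $\calO$. Given $p$, choose $\Sigma\ni p$ and a prime $r\notin\Sigma$ with $r\equiv11\pmod{72}$, and with $p\nmid r+1$ if $p>3$. Then $2(r+1)/24$ is a unit in $\calO$. Theorem \ref{thm:lift} gives $24\dv(F)\in Z(B)\otimes\calO$. By faithful flatness, $24\dv(F)\in Z(B)\otimes\Z_{(p)}$. As this holds for all $p$, we have $24\dv(F)=Z(f')$ for some $f'\in B$. By the Koecher principle, $F^{24}/\Psi(z,f')$ is constant.
\end{proof}

\begin{remark}\label{rem:ker}
If $f\in M^!_{k,L^-}$ and $Z(f)=0$, then $P_\Sigma f=0$. To see this we may assume that $f$ is rational. Then Proposition \ref{prop:diff}(ii) applies to $F=1$ and all rational multiples of $f$.
\end{remark}

\section{Lattices for which an exponent is needed}\label{sect:6}

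We use the Eisenstein series $E^{(r)}(\tau)=(rE_2(r\tau)-E_2(\tau))/(r-1)$ of weight $2$. Its expansion at the cusp $0$ is $-\frac1rE^{(r)}(\tau/r)$. At both cusps we have $E^{(11)}\equiv1\pmod{12}$ over $\Z[1/55]$, and $E^{(3)}\equiv1\pmod4$ over $\Z[1/3]$.

\subsection{A lattice of prime level}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(i)]
For $L=\II_{26,2}(11)$, the divisor of $\Phi_{12}$ is $\frac12Z(11,0)$. Suppose that $f\in M^!_{-12,L^-}$ has principal part with coefficients in $\Z$, and that $Z(f)=h\dv(\Phi_{12})$. Let $c'$ be the principal part of $f$ minus $h\,e(-11\tau)\frake_0$.

By strong approximation, each class $\mu\neq0$ contains primitive vectors of $L'$ of every positive norm $m\in Q(\mu)+\Z$. So $\sum_{t\geq1}c'(-t^2m,t\mu)=0$ for these pairs. By M\"obius inversion, this remains true when $t$ is restricted to the powers of $11$. With the integers $u(m)=\sum_{i\geq0}c'(-121^im,0)$, we therefore have
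\[
c'(-m,\mu)=\delta_{\mu,0}\,u(m)-u(121m)\qquad(m>0,\ m\in Q(\mu)+\Z).
\]

Put $G=\Delta(11\tau)E^{(11)}(\tau)=\sum a(m)e(m\tau)$. Let $\varphi=\frake_0-\frac1{10}\sum\frake_\mu$, where $\mu$ runs through the non-zero elements of an isotropic line in $L'/L$. This vector is fixed by $\Gamma_0(11)$, and the sum of its entries is zero. Hence the trace of $G\varphi$ to $\SL_2(\Z)$ is a cusp form $g$ of weight $14$ for $L$ with $g_0=G$. The transformation law under $\tau\mapsto-1/\tau$ gives
\[
\sum_\mu g_\mu(121\tau)=-11\,\Delta(11\tau)E^{(11)}(11\tau)=:\sum a^*(m)e(m\tau).
\]
The form $\sum_\mu f_\mu g_\mu$ has weight $2$ and level $1$, so its constant term vanishes. This means that
\[
h\,a(11)+\sum_{m\ge1}u(m)\big(a(m)-a^*(m)\big)=0 .
\]
Since $a(11)=1$ and $a(m)\equiv a^*(m)\pmod{12}$, we obtain $12\mid h$.
\end{proof}

\subsection{An obstruction of order $8$}
We take $p=2$ and $k=-13$. Let $D=\Z^2$ with the form $4x^2+40y^2$, and put $L^+=\II_{26,2}\oplus D$. Let $N=160\cdot33$. Let $T$ be a set of four primes congruent to $-1$ modulo $N$, to be chosen below. The lattice $D$ is hyperbolic at $11$ and anisotropic modulo each $q\in T$. We define $L\subset L^+$ by
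\[
L_{11}=U(11)^{15},\qquad L_q=U(q)^{14}\oplus D_q\quad(q\in T),\qquad L_q=L_q^+\quad\text{otherwise},
\]
where $U(q)\subset U$ has index $q$. Put $\Sigma=\{2,5,11\}\cup T$ and $\frakG=\SL_2(\F_3)$.

\begin{lemma}\label{lem:pp}
Let $f\in(\calM\otimes S_2)^{K_2}$. If all translates of $f$ under $\prod_{q\ne2}K_q$ have principal parts with coefficients in $\calO$, then $f$ is integral.
\end{lemma}

\begin{proof}
Apply the maps $\theta_i\otimes\theta_j'$ for the two summands of $D_2$. Their matrix is invertible over $\calM_*^\circ$, and they are given by holomorphic theta series. So it suffices to treat scalar forms of weight $-12$ and odd level. If such a form is not integral, scale it to have $\nu=0$. The product of its conjugates under $\SL_2(\Z)$ then has $\nu=0$ and no pole modulo the maximal ideal of $\calO$. This is impossible, because it is a negative power of $\Delta$ times a polynomial in $j$.
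\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sharp}(ii)]
We apply Proposition \ref{prop:koszul} to $(\calM^\circ\otimes S_2)^{K_2}$ and $\Sigma\setminus\{2\}$. We take invariants under the principal congruence subgroup of level $3$ outside $\Sigma$. The lattices $L_2$ and $L_5$ split $U$. So we get a complex of $\calO[\frakG]$-modules $\calK_J$, for $J\subset T\cup\{11\}$, which resolves $\mathcal Q=P_\Sigma\calK_\emptyset$. The modules
\[
Y_J=\calK_J/\Tr_{11}\calK_{J\cup\{11\}},\qquad J\subset T,
\]
then form a resolution of $\mathcal Q$ of length $4$. Its iterated connecting map
\[
\partial:\mathcal Q^\frakG\longrightarrow H^4(\frakG,Y_T)
\]
vanishes on $P_\Sigma(\calK_\emptyset^\frakG)$. We show that $4\partial\neq0$.

1. \emph{A smaller complex.} For $q\in T\cup\{11\}$, the condition $\Pi u=0$ shows that the elements of $\calK_q$ have the form $g\otimes\one_{L_q}$. The vector $\one_{L_{11}}$ is fixed by $K'_{11}$, so for $q=11$ the condition on $g$ is $\Tr'g=0$. For $q\in T$, the $q+1$ translates of $\one_{L_q}$ under $K_q'$ span a space of dimension $q$, by Step 3 in the proof of Proposition \ref{prop:p}. Their only relation is that their sum is zero. So the condition is that $g$ is fixed by $K_q'$.

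Summation over $L_q^+/L_q$ is a $K_q$-equivariant split surjection $e_q:S_q\to\calO$ with $e_q(\one_{L_q})=1$. The $e_q$ map $\calK_\bullet$ onto a complex $\calK_\bullet^+$ of forms with values in $\C[D'/D]$, whose differentials are the ordinary traces.

The terms of the kernel have no higher $\frakG$-cohomology. Indeed, $\ker(e_q)$ is free over $\calO[\pm1]$, since $-1$ fixes only $0$ in $L_q'/L_q$. Projectivity is detected on elementary abelian subgroups \cite{Ch}, and $-1$ is the only involution in $\SL_2(\F_q)$. So $\ker(e_q)$ is projective over $\calO[\SL_2(\F_q)]$. Each term of the kernel is a direct sum of modules $(X\otimes\ker(e_q))^{\SL_2(\F_q)}$, where $X$ is a module of forms of principal level $q$ at $q$. Such a module is a $\frakG$-direct summand of a power of $X$. Finally $H^i(\frakG,X)=0$ for $i>0$, because the level $q$ is already small.

2. \emph{The choice of $T$.} Let $J\subset T$ and $f\in\calK_J^+$. There is a unique $I_{11}$-invariant harmonic Maass form $u$ with
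\begin{equation}\label{eq:u}
\Tr'u=0,\qquad\Tr u=f ,
\end{equation}
where the traces are taken at $11$. In fact, the first equation determines the principal part of $w'u$ from that of $u$. The second then reads $(1-C)u=f$, and $C$ is locally nilpotent on principal parts. This also shows that the principal parts of $u$ have coefficients in $\calO$.

In particular $\Tr_{11}$ is injective on $\calK^+_{J\cup\{11\}}$. Let $Y_J^+$ be its cokernel. By Step 1, the kernel of $Y_J\to Y_J^+$ has no higher cohomology. By Lemma \ref{lem:pp}, the map $f\mapsto u$ embeds $Y_J^+$ into a finite dimensional subspace of $(\calH/\calM)\otimes\C[D'/D]$. This subspace is dual to a space of cusp forms of weight $15$ under the residue pairing, and the image is bounded.

After the substitution $\tau\mapsto\tau/\prod_{q\in J}q$, the image becomes one of two modules of level $N$. They depend only on the parity of $|J|$, and not on $T$. The differential $\Tr_q$ becomes the Hecke operator $T_q$, up to a power of $q$. These operators are simultaneously diagonalizable, and their eigenvalues are traces of Frobenius in finitely many odd two-dimensional $2$-adic Galois representations \cite{De1}. As in \cite{Se2}, we use the Chebotarev theorem to choose the primes $q\in T$ with Frobenius close to complex conjugation. Then $q\equiv-1\pmod N$, and $T_q$ is as small as we like. We choose $T$ so that all maps $\Tr_q$ in $Y_\bullet^+$ are divisible by $8$.

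3. \emph{A trivial direct summand of $Y_T$.} The weak Jacobi form
\[
\phi=\frac{\vartheta(3z_1)\vartheta(9z_2)}{\vartheta(z_1)\vartheta(z_2)}\qquad(\tau'=\tau)
\]
has weight $0$, index $D$, coefficients in $\Z$, and the value $27$ at $z=0$. The theta decomposition of $\phi/\Delta$ is an integral form $f^+$ of weight $-13$ for $L^+$. The product of the primes in $T$ is $1$ modulo $N$. So rescaling $\tau$ identifies $Y_T$ with the module $Y_\emptyset$ that is obtained when $T$ is empty. In this way $f^+\otimes\one_{L_{11}^+}$ defines an element $y\in Y_T^\frakG$. We construct an invariant functional $\Lambda:Y_T\to\calO$ such that $\Lambda(y)$ is a unit.

Pair with the theta series of $D\cap L$, and then sum over the remaining part of $L_{11}^+/L_{11}$. This maps $\calK_T$ equivariantly to integral scalar forms of weight $-12$ for $\Gamma(3)$. It maps $\Tr_{11}\calK_{T\cup\{11\}}$ to traces of weakly holomorphic forms killed by $\Tr'$, and it maps $f^+\otimes\one_{L_{11}^+}$ to $27\cdot11^{14}/\Delta$. For a scalar form $f$ in the target, define $u$ by \eqref{eq:u} and put
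\[
\Lambda(f)=\tfrac14\{u,\Delta E^{(11)}\}.
\]
Here $\{u,g\}$ is the sum of the residues of $2\pi i\,u^+g\,d\tau$ at the cusps of $\Gamma(3)\cap\Gamma_0(11)$, and $u^+$ is the holomorphic part of $u$. The functional $\Lambda$ is invariant, and it vanishes if $u$ is weakly holomorphic. It takes values in $\calO$, because
\[
\{u,\Delta E^{(11)}\}\equiv\{u,\Delta E^{(3)}\}\pmod 4,
\]
and the right hand side is the sum of the residues of $2\pi i\,f\Delta E^{(3)}d\tau$ for $\Gamma(3)$, which is zero. For $f=1/\Delta$, the form $u$ has level $\Gamma_0(11)$. Its principal part is $e(-\tau)$ at $\infty$ and zero at $0$. Hence $\Lambda(1/\Delta)=12/4=3$, and $\Lambda(y)$ is a unit.

4. \emph{A class of order $8$.} Let $\zeta$ generate $H^4(\frakG,\calO)\cong\calO/8\calO$. By Step 3, the class $\zeta y\in H^4(\frakG,Y_T)$ is not killed by $4$. We claim that it lies in the image of $\partial$.

Let $\mathcal C_\bullet$ be the Koszul complex of $(8,8,8,8)$ over $\calO$, with trivial action. By Step 2, the elements $\prod_{q\in T\setminus J}(\frac18\Tr_q)\,y\in Y_J^+$ define a map $\mathcal C_\bullet\to Y_\bullet^+$ sending the top generator to $y$. The complex $\mathcal C_\bullet$ is isomorphic to the Koszul complex of $(8,0,0,0)$. Hence the edge map $\mathbb H^0(\frakG,\mathcal C_\bullet)\to H^4(\frakG,\calO)$ is onto. So the image of $\zeta y$ in $H^4(\frakG,Y_T^+)$ comes from $\mathbb H^0(\frakG,Y^+_\bullet)$. The kernel of $Y_\bullet\to Y_\bullet^+$ has no higher cohomology. Therefore $\mathcal Q^\frakG=\mathbb H^0(\frakG,Y_\bullet)$ maps onto $\mathbb H^0(\frakG,Y^+_\bullet)$, and $H^4(\frakG,Y_T)\cong H^4(\frakG,Y_T^+)$. This proves the claim.

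5. \emph{The divisor.} Choose $\tilde f\in\calK_\emptyset$ such that $P_\Sigma\tilde f$ is invariant and $\partial(P_\Sigma\tilde f)=\zeta y$. Let $f\in M^!_{k,L^-}$ be the average of $\tilde f$ over $\frakG$. Then $P_\Sigma f=P_\Sigma\tilde f$, so $f-\tilde f$ lies in $\sum_q\Tr_q\calK_{\{q\}}\otimes\C$.

The primes in $T\cup\{11\}$ are $-1$ modulo $3$. So on $\calK_{\{q\}}$, formula \eqref{eq:global} holds with $-qx$ in place of $qx$. In \eqref{eq:mult}, replace $t\lambda$ by $\chi(t)t\lambda$, where $\chi$ is the character of $\Q_{>0}$ which is $-1$ on all primes. The resulting functional kills each $\Tr_q\calK_{\{q\}}$. It is integral on $\tilde f$, and it agrees with \eqref{eq:mult} on the even form $f$. Hence $Z(f)$ has multiplicities in $\calO$. In other words, $Z(f)\in\mathcal D\otimes\calO$, where $\mathcal D$ is the group of divisors on $\D^+$ with a positive multiple in $Z(B)$, and $B$ is as in the proof of Theorem \ref{thm:main}.

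Suppose that $4Z(f)=Z(f')$ with $f'\in B\otimes\calO$. Then $f'\in\calK_\emptyset^\frakG$ by Lemma \ref{lem:pp}, and $4P_\Sigma f=P_\Sigma f'$ by Remark \ref{rem:ker}. This gives $4\zeta y=0$, a contradiction. So the torsion group $\mathcal D/Z(B)$ has an element of order $8$. Since $\D^+$ is simply connected, every element of $\mathcal D$ is the divisor of a root of a Borcherds product, and such a root is a special modular form.
\end{proof}

\end{document}
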